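# Counterexamples to the Eisenbud–Mazur conjecture, and uniform bounds for symbolic powers in normal domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Eisenbud–Mazur conjecture: there is an explicit prime $P\subset\mathbb C[[z_1,\dots,z_{200}]]$ with $P^{(2)}\not\subseteq\mathfrak mP$. More generally, for every $m$ we construct a prime in a complex power series ring with $P^{(m)}\not\subseteq\mathfrak mP$. In contrast, the conjecture holds in height two, in all characteristics. We also solve the uniform symbolic topology problem for excellent normal local domains and for normal domains essentially of finite type over a field.

## 1. Introduction

For an ideal $I$ of a Noetherian ring $R$, the symbolic power $I^{(n)}$ consists of the $f\in R$ such that $wf\in I^n$ for some nonzerodivisor $w$ on $R/I$. A bar over an ideal denotes integral closure; see [SH] for its standard properties. We address the two problems behind the paper [TY] of Takagi and Yoshida.

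### The Eisenbud–Mazur conjecture

Motivated by deformation rings of Galois representations, Eisenbud and Mazur [EM] conjectured that $P^{(2)}\subseteq\mathfrak mP$ for every prime $P$ of a regular local ring $(R,\mathfrak m)$ of equal characteristic zero.

This is known for special classes, including quasi-homogeneous and licci ideals [EM, Hü]. The analogous statement fails in positive characteristic [EM] and in mixed characteristic [KR]. The best general result I know is $I^{(h+1)}\subseteq\mathfrak mI$, where $h$ is the largest height of an associated prime of $I$. It is due to Hochster–Huneke [HH2] and Takagi–Yoshida [TY], and to Murayama [Mu] in mixed characteristic.

We show that the conjecture is false, and that no fixed exponent can replace $2$.

**Theorem A.** *Let $k$ be a field of characteristic zero and let $m\ge2$. There are a ring $R=k[[z_1,\dots,z_\nu]]$, a prime $P\subset R$ and a polynomial $F$ such that*
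$$F\in P^{(m)},\qquad F\notin\mathfrak mP,\qquad \partial F/\partial z_i\in P^{m-1}\ \text{ for all }i.$$

For $m=2$ the example is easy to state. Consider the $10$-dimensional algebra
$$k[x,y]/\mathfrak b,\qquad \mathfrak b=(2xy^2+5x^4,\ 2x^2y+5y^4)+(x,y)^5. \tag{1}$$
Multiplication by $x$ and $y$ gives a pair of $10\times10$ matrices. Let $X,Y$ be generic $10\times 10$ matrices, so that $\nu=200$. Then $P$ is generated by the polynomials vanishing on the simultaneous conjugacy class of this pair, and
$$F=\operatorname{tr}(X^2Y^2+X^5+Y^5).$$

Since $F\in\overline{(\partial F)}\subseteq P$, the element $F$ is also a minimal generator of the integral closure of its Jacobian ideal. This answers [Hu2, Problem 0.1].

In the positive direction, the exponent $h+1$ can be lowered.

**Theorem B.** *Let $I$ be a proper radical ideal of height at least two in a regular local ring $(R,\mathfrak m)$ of any characteristic. If $h$ is the largest height of a minimal prime of $I$, then $I^{(h)}\subseteq\mathfrak mI$.*

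The case $h=2$ proves [TY, Conjecture 3.5], without its $F$-purity hypothesis.

### Uniform symbolic topologies

In a regular ring of dimension $d\geq 1$, one has $I^{(dn)}\subseteq I^n$ for all $I$ and $n$. This is due to Ein–Lazarsfeld–Smith, Hochster–Huneke, Ma–Schwede and Murayama [ELS, HH1, MS, Mu].

For a prime $P$ of an excellent normal domain, Swanson's theorem [Sw] gives $P^{(hn)}\subseteq P^n$ with $h$ depending on $P$. The uniform symbolic topology problem, which goes back to Huneke–Katz–Validashti [HKV], asks whether $h$ can be chosen independently of $P$, in particular for complete normal local domains. Positive answers were known for:

- large classes of isolated singularities [HKV];
- certain abelian extensions of regular rings [HK];
- $F$-finite strongly $F$-regular rings, by Polstra [Po];
- complex singularities of klt type, by Luo–Polstra [LP].

**Theorem C.** *Let $R$ be a normal domain that is either excellent and local, of any characteristic, or essentially of finite type over a field. There is an integer $h$ such that $I^{(hn)}\subseteq I^n$ for all ideals $I\subseteq R$ and all $n\ge1$.*

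Theorem A is proved in §§2–3, Theorem B in §4, and Theorem C in §5. The three proofs are independent, and §2 alone disproves the Eisenbud–Mazur conjecture.

## 2. Traces as minimal generators

In §§2–3, $k$ has characteristic zero. Let $T=k\langle x_1,\dots,x_r\rangle$ be the free associative algebra, $T_+$ its augmentation ideal, and $[T,T]$ the linear span of the commutators. The nonempty words, taken up to rotation, form a basis of $T_+/[T,T]$.

Let $S$ be the polynomial ring in the entries of generic $n\times n$ matrices $X=(X_1,\dots,X_r)$. Let $\mathfrak m$ be the ideal of the origin and $\widehat S$ the $\mathfrak m$-adic completion. The group $GL_n$ acts by simultaneous conjugation. We use the two fundamental theorems of matrix invariants [Pr].

**(I)** Every equivariant polynomial map $\operatorname{Mat}_n^r\to\operatorname{Mat}_n$ is a linear combination of maps $\operatorname{tr}u_1(X)\cdots\operatorname{tr}u_l(X)\cdot u_0(X)$. Here $l\ge0$, the $u_i$ are words, and $u_1,\dots,u_l$ are nonempty.

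**(II)** Let $u$ run over the nonempty words up to rotation. The monomials in the $\operatorname{tr}u(X)$ that have degree at most $n$ in $X$ are linearly independent.

Traces of noncommutative potentials are familiar from the theory of Jacobi algebras [Gi]. The following criterion shows when they are minimal generators.

**Proposition 2.1.** *Let $\pi:T\to\operatorname{Mat}_n(k)$ be a representation with $\pi(T_+)$ nilpotent, and let $\mathfrak a=\ker\pi$. Let $P\subset S$ be the ideal of the orbit of $(\pi(x_1),\dots,\pi(x_r))$.*

1. *$P\widehat S$ is a prime ideal.*
2. *If $W\in T_+$ and $W\notin T_+\mathfrak a+[T,T]$, then $F=\operatorname{tr}W(X)$ lies in $P$ but not in $\mathfrak mP\widehat S$.*

*Proof.* The ideal $P$ is the kernel of a map $S\to k[GL_n]$. It is therefore prime, and its formation commutes with field extension. By faithful flatness we may assume that $k$ is algebraically closed.

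In a suitable basis, $\pi(T_+)$ consists of strictly upper triangular matrices. Hence $T_+^n\subseteq\mathfrak a$, and $\operatorname{tr}u(X)\in P$ for all $u\in T_+$. Conjugating by $\operatorname{diag}(t^n,\dots,t)$ and letting $t\to0$ shows that $P\subseteq\mathfrak m$.

(1) The action of $GL_n$ lifts to the normalization $\widetilde Z$ of $Z=\operatorname{Spec}S/P$. The finitely many points of $\widetilde Z$ above the origin are fixed, because $GL_n$ is connected. Invariant functions separate distinct fixed points, because $GL_n$ is reductive. But $\widetilde Z$ has a dense orbit, so its invariant functions are constant. Thus exactly one point lies above the origin. The completed local ring of $\widetilde Z$ at this point is a normal domain, and it contains $\widehat S/P\widehat S$.

(2) We have seen that $F\in P$. Suppose $F\in\mathfrak mP\widehat S\cap S$. Since $P/\mathfrak mP$ is unchanged by completion, $F\in\mathfrak mP$. So
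$$F=\sum_i\operatorname{tr}(X_iG_i)\qquad\text{with }G_i\in\operatorname{Mat}_n(P).$$
The linear map $(G_i)\mapsto\sum\operatorname{tr}(X_iG_i)$ is equivariant for the action $(g\cdot G)(X)=gG(g^{-1}Xg)g^{-1}$ on $\operatorname{Mat}_n(P)$, and $F$ is invariant. Applying the Reynolds operator, we may assume that each $G_i$ is an equivariant map.

By (I), $G_i=g_i(X)+G_i'$, where $g_i\in T$ and each term of $G_i'$ contains the trace of a nonempty word as a factor. Both $G_i$ and $G_i'$ vanish at $\pi$. Hence $g_i\in\mathfrak a$.

Put $V=W-\sum x_ig_i$. Then $\operatorname{tr}V(X)=\sum\operatorname{tr}(X_iG_i')$ is a linear combination of products of at least two traces of nonempty words. By (II), the homogeneous components of $V$ of degree at most $n$ lie in $[T,T]$. The remaining components lie in $T_+^{n+1}\subseteq T_+\mathfrak a$. Thus $W\in T_+\mathfrak a+[T,T]$, a contradiction. ∎

We also use the following consequence of the Zariski–Nagata theorem:
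$$F\in P\ \text{ and all first partials of $F$ lie in }P^e\quad\Longrightarrow\quad F\in P^{(e+1)}\subseteq(P\widehat S)^{(e+1)}. \tag{2}$$
Indeed, all derivatives of $F$ of order at most $e$ then lie in $P$.

**Proof of Theorem A for $m=2$.** Let $f=x^2y^2+x^5+y^5$, so that the ideal in (1) is $\mathfrak b=(f_x,f_y)+(x,y)^5$. Its image in the $15$-dimensional space $k[x,y]/(x,y)^5$ has basis $f_x,f_y,x^3y,x^2y^2,xy^3$. So $\mathfrak b$ has colength $10$.

Let $\pi$ be the representation of $T=k\langle x,y\rangle$ on $k[x,y]/\mathfrak b$. Its kernel $\mathfrak a$ is the preimage of $\mathfrak b$. Put $W=x^2y^2+x^5+y^5\in T$.

Define a linear functional $\lambda$ on $k[x,y]$ by
$$\lambda(x^2y^2)=5,\qquad\lambda(x^5)=\lambda(y^5)=-2,$$
and $\lambda=0$ on all other monomials. For a nonconstant monomial $u$, the polynomial $uf_x$ involves one of these three monomials only if $u=x$, and $\lambda(xf_x)=10-10=0$. The same holds for $f_y$ by symmetry. Hence $\lambda$ kills $(x,y)\mathfrak b$, whereas $\lambda(f)=1$. Therefore $W\notin T_+\mathfrak a+[T,T]$.

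By Proposition 2.1, $P\widehat S$ is prime and $F=\operatorname{tr}W(X,Y)\in P\setminus\mathfrak mP\widehat S$. The partial derivatives of $F$ are the entries of
$$XY^2+Y^2X+5X^4\qquad\text{and}\qquad X^2Y+YX^2+5Y^4.$$
These matrices vanish on the orbit of $\pi$. By (2), $F\in(P\widehat S)^{(2)}$. ∎

**Remark.** Let $O=S_{\mathfrak m}$, and choose an ideal $J\subsetneq PO$ with $J+(F)=PO$. Since $dF\in P\Omega_{O/k}$, the noninjective surjection $O/J\to O/PO$ induces an isomorphism $\Omega_{(O/J)/k}\otimes O/PO\to\Omega_{(O/PO)/k}$. In the terminology of [EM], this is a nontrivial evolution of a local domain in characteristic zero.

## 3. Arbitrarily high symbolic powers

Fix $e=m-1\ge1$. We need a trace function whose derivatives lie in $P^e$. We use a Chern–Simons functional, whose derivative is the $e$-th power of a curvature. It is built on the following algebra.

### 3.1. A nilpotent algebra with a cyclic cycle

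For a nonunital associative algebra $N$, put
$$b'(a_0\otimes\cdots\otimes a_p)=\sum_{i=1}^p(-1)^i\,a_0\otimes\cdots\otimes a_{i-1}a_i\otimes\cdots\otimes a_p,$$
and $\mu(a_0\otimes\cdots\otimes a_p)=a_0\cdots a_p$.

**Proposition 3.1.** *There are a finite-dimensional nilpotent $k$-algebra $N$, a linear map $\tau:N\to k$ with $\tau(ab)=\tau(ba)$, and a tensor $\xi\in N^{\otimes(2e+1)}$ invariant under cyclic rotation, such that $b'\xi=0$ and $\tau(\mu\xi)\ne0$.*

The proof discretizes a circle bundle whose Euler class has nonzero $e$-th power. Step 3 is a version of the local formula for powers of the Euler class [Ko, MnS]. For a related phenomenon in nilpotent Lie algebras when $e=1$, see [Co].

*Proof.* **Step 1: lengths of edges.** Take the standard $\mathbb Z^{2e}$-periodic triangulation of $\mathbb R^{2e}$, with vertex set $\mathbb Z^{2e}$, which subdivides each unit cube. For a large integer $L$, it induces a triangulation of the oriented torus $M=(\mathbb R/L\mathbb Z)^{2e}$. Each vertex has fewer than $9^e$ neighbours. Put $\gamma=9^{-e}/2$, which is independent of $L$.

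The form $\Omega=L^{-2}\sum_{i=1}^e dy_{2i-1}\wedge dy_{2i}$ has integral periods, and $\int_M\Omega^e=e!$. Let $\kappa(u,v,w)=\int_{[u,v,w]}\Omega$ be the associated simplicial cocycle. (All simplicial cochains are alternating.) By integrality, there is a real $1$-cochain $\beta$ with $d\beta\equiv\kappa\pmod{\mathbb Z}$.

After adding the coboundary of a $0$-cochain, we may assume that every $\beta(u,v)$ has distance at least $\gamma$ from $\mathbb Z$. To see this, choose the $0$-cochain one vertex at a time. Each previously treated neighbour excludes an arc of length $2\gamma$ in $\mathbb R/\mathbb Z$, and these arcs cannot cover the circle.

Define the *length* $\ell(u,v)\in[\gamma,1-\gamma]$ of an oriented edge to be the fractional part of $\beta(u,v)$. Then $\ell(u,v)+\ell(v,u)=1$. The length of an edge path is the sum of the lengths of its edges. For large $L$ we have:

$(*)$ *On every triangle $|\kappa|<\gamma$, and every closed edge path of length at most $3$ has length within $\gamma$ of an integer.*

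The first assertion is clear. A path as in the second has at most $3/\gamma$ edges, so it lifts to a closed path in $\mathbb R^{2e}$ once $L>3/\gamma$. Up to translation, these lifts belong to a finite set independent of $L$. Each bounds an integral $2$-chain $c$, and the length of the path is congruent modulo $\mathbb Z$ to $\kappa(c)=O(L^{-2})$. We fix $L$ satisfying $(*)$.

**Step 2: cyclic orders.** For a triangle $(u,v,w)$, the number
$$\ell(u,v)+\ell(v,w)+\ell(w,u)-\kappa(u,v,w)$$
is an integer strictly between $0$ and $3$. If it is $1$, call $(u,v,w)$ *positive* and put $s(u,v,w)=1$. If it is $2$, put $s(u,v,w)=-1$. The cochain $\ell-\frac12$ is alternating, and
$$s/2=\kappa-d(\ell-\tfrac12).$$
So $s/2$ is a cocycle representing $[\Omega]$. For a positive triangle,
$$\ell(u,w)=\ell(u,v)+\ell(v,w)-\kappa(u,v,w)>\ell(u,v). \tag{3}$$
Since $s$ is alternating, $(u,v,w)$ is positive exactly when $\ell(u,v)<\ell(u,w)$.

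Call an ordering $(u_0,\dots,u_p)$ of the vertices of a simplex *positive* if $(u_i,u_j,u_l)$ is positive whenever $i<j<l$. Every simplex has exactly one positive ordering starting at a given vertex $u_0$. Indeed, the other vertices must be listed by increasing $\ell(u_0,\cdot)$, and the identity $ds=0$ then gives positivity of the triples not containing $u_0$. Rotations and subsequences of positive orderings are positive.

The positive orderings of a $2e$-simplex $\sigma$ differ by rotations, which are even permutations. Put $\varepsilon(\sigma)=1$ if they agree with the orientation of $M$, and $\varepsilon(\sigma)=-1$ otherwise.

**Step 3: the signs do not cancel.** On a positively ordered $p$-simplex with barycentric coordinates $t_0,\dots,t_p$, put
$$\eta=\sum_{1\le i<j\le p}dt_i\wedge dt_j.$$
This is the unique constant $2$-form whose integral over each triangle of the simplex is $s/2$. For triangles containing $u_0$ the integral is computed directly, and for the others it follows from Stokes' theorem.

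By uniqueness, these forms agree on common faces. They define a closed piecewise polynomial form representing $[s/2]=[\Omega]$. The de Rham isomorphism for such forms is multiplicative [Su], so $\int_M\eta^e=e!$.

The skew-symmetric matrix with all entries above the diagonal equal to $1$ has Pfaffian $1$. Hence $\eta^e=e!\,dt_1\wedge\cdots\wedge dt_{2e}$ on a $2e$-simplex $\sigma$, and its contribution to the integral is $\varepsilon(\sigma)e!/(2e)!$. Therefore
$$\sum_\sigma\varepsilon(\sigma)=(2e)!. \tag{4}$$

**Step 4: the algebra.** Let $N$ be the nonunital algebra with one generator $[uv]$ for each oriented edge, and with the following relations:

- $[uv][vw]=[uw]$ for every positive triangle $(u,v,w)$;
- every word with more than $2/\gamma$ letters is zero.

It is finite-dimensional and nilpotent.

Define $\tau$ on words to be $1$ if the word is a closed edge path of length less than $3/2$, and $0$ otherwise. This is invariant under rotation of words, and it vanishes on words with more than $2/\gamma$ letters.

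Applying a relation of the first kind inside a word does not affect whether the word is a closed path. By (3), it changes the length by less than $\gamma$. By $(*)$, no closed path has length within $\gamma$ of $3/2$. So $\tau$ descends to a trace on $N$.

Set
$$\xi=\sum_\sigma\ \sum_{(u_0,\dots,u_{2e})}\varepsilon(\sigma)\,[u_0u_1]\otimes[u_1u_2]\otimes\cdots\otimes[u_{2e}u_0],$$
where $\sigma$ runs over the $2e$-simplices and the inner sum runs over the positive orderings of $\sigma$. This tensor is invariant under rotation.

The $i$-th term of $b'$ deletes the vertex $u_i$, for $1\le i\le2e$. Fix a positive ordering $(v_0,\dots,v_{2e-1})$ of a $(2e-1)$-simplex. It arises exactly once from each of the two adjacent simplices $\sigma$, namely from the positive ordering of $\sigma$ starting at $v_0$. Its coefficient $(-1)^i\varepsilon(\sigma)$ is its incidence number in $\partial\sigma$, where $\sigma$ is oriented as $M$ is. The two contributions cancel, so $b'\xi=0$.

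Finally, each product $[u_0u_1]\cdots[u_{2e}u_0]$ equals $[u_0u_{2e}][u_{2e}u_0]$, which is a closed path of length $1$. By (4), $\tau(\mu\xi)=(2e+1)!\neq0$. ∎

### 3.2. Proof of Theorem A

We use Quillen's formalism of algebra cochains [Qu]. For an algebra $E$ and $p\ge1$, let $C^p(E)=\operatorname{Hom}_k(N^{\otimes p},E)$. These spaces form a differential graded algebra, with product $(\phi\psi)(a\otimes b)=\phi(a)\psi(b)$ and differential $\delta\phi=\phi\circ b'$. For $\rho\in C^1(E)$, put $\omega_\rho=\delta\rho+\rho^2$. Explicitly,
$$\omega_\rho(a\otimes b)=\rho(a)\rho(b)-\rho(ab).$$

Let $T$ be the tensor algebra of the vector space $N$, and let $\iota\in C^1(T)$ be the inclusion. Let $\mathfrak a$ be the kernel of the natural map from $T$ onto the unital algebra $k\oplus N$. The left regular representation of $k\oplus N$ gives $\pi:T\to\operatorname{Mat}_n(k)$ with kernel $\mathfrak a$ and with $\pi(T_+)$ nilpotent. Define
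$$W=\int_0^1\big(\iota\,(t\,\delta\iota+t^2\iota^2)^e\big)(\xi)\,dt\ \in T_+ .$$
The integral is the formal integral of a polynomial in $t$.

Modulo $\mathfrak a$ we have $\delta\iota=-\iota^2$. So the image of $W$ in $N$ is $\mu\xi$ times the nonzero rational number $\int_0^1(t^2-t)^e\,dt$. Applying $\tau$ shows that $W\notin\mathfrak a+[T,T]$. By Proposition 2.1, $P\widehat S$ is prime and $F=\operatorname{tr}W(X)\in P\setminus\mathfrak mP\widehat S$.

It remains to compute $dF$. Identify the space of matrix tuples with $C^1(\operatorname{Mat}_n(k))$. For a matrix-valued cochain $\phi$ of degree $2e+1$, put $\langle\phi\rangle=\operatorname{tr}\phi(\xi)$. The properties of $\xi$ give
$$\langle\phi\psi\rangle=\langle\psi\phi\rangle,\qquad\langle\delta\phi\rangle=0$$
in the appropriate degrees. Consider the polynomial $1$-form $\alpha_\rho(u)=\langle u\,\omega_\rho^e\rangle$ on this space. By construction, $F(\rho)=\int_0^1\alpha_{t\rho}(\rho)\,dt$.

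We check that $\alpha$ is closed. Fix $\rho$, write $\omega=\omega_\rho$, and put
$$D\phi=\delta\phi+\rho\phi-(-1)^{\deg\phi}\phi\rho.$$
Then $D$ is a graded derivation, $D\omega=0$, and $\langle D\phi\rangle=0$ for $\phi$ of degree $2e$. The derivative of $\omega$ in the direction $v$ is $Dv$. Hence
$$d\alpha(v,u)=\sum_{i+j=e-1}\big\langle u\,\omega^i(Dv)\,\omega^j-v\,\omega^j(Du)\,\omega^i\big\rangle=-\sum_{i+j=e-1}\big\langle D(u\,\omega^iv\,\omega^j)\big\rangle=0.$$

The polynomial Poincaré lemma now gives $dF=\alpha$. Every point $\rho$ of the orbit of $\pi$ is multiplicative on $N$. So the entries of the matrices $\omega_\rho(a\otimes b)$, viewed as polynomials in $\rho$, lie in $P$. Thus the coefficients of $\alpha$ lie in $P^e$. By (2), $F\in(P\widehat S)^{(e+1)}$. ∎

## 4. Proof of Theorem B

We use the method of extracting roots from [HH1, Mu], with the following known facts. Let $R'$ be a complete local domain with perfect residue field.

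- There is a balanced big Cohen–Macaulay $R'$-algebra $B$ such that $\overline{J^h}\subseteq JB$ for every ideal $J\subseteq R'$ generated by $h$ elements [Mu, §2].
- For such a $B$, one has $\mathfrak cB\cap R'\subseteq\overline{\mathfrak c}$ for every ideal $\mathfrak c\subseteq R'$ [Ho].

Suppose $f\in I^{(h)}\setminus\mathfrak mI$. Write $I=I'+(f)$ with $I':f=\mathfrak m$. Since $\operatorname{ht}I\ge2$, we can choose $g\in I^h\setminus(f)$.

The ideal $I$ is generated by $h$ elements after semilocalizing at its minimal primes. So there are an $h$-generated ideal $J\subseteq I$ and a nonzerodivisor $w$ on $R/I$ with $wf,wg\in J^h$. These relations survive any flat local extension in which $\mathfrak m$ generates the maximal ideal. We may therefore assume that $R$ is complete with perfect residue field.

The ideal $(f)$ is integrally closed. So there is a discrete valuation $v$, nonnegative on $R$ and positive on $\mathfrak m$, with $v(g)<v(f)$. Choose $n$ with $v(g)<n\,v(\mathfrak m)$. Form the domain $R'=R[f^{1/n},g^{1/n}]$ inside an algebraic closure of the fraction field, and take $B$ as above. Then
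$$w\,g^{1/n}f^{1-1/n}\in\overline{J^hR'}\subseteq IB.$$

As $R$ is regular, $B$ is flat over $R$. We may thus cancel $w$, and we obtain $g^{1/n}f^{1-1/n}-bf\in I'B$ for some $b\in B$. Multiplying by $f^{1/n}$ and using flatness again gives
$$g^{1/n}-bf^{1/n}\in I'B:f=\mathfrak mB.$$
Hence $g^{1/n}$ is integral over $(f^{1/n},\mathfrak m)R'$. Extending $v$ to $R'$ yields $v(g)/n\ge\min\{v(f)/n,\ v(\mathfrak m)\}$, a contradiction. ∎

## 5. Proof of Theorem C

Throughout, $A$ is a polynomial ring over a field or a complete regular local ring. Let $d=\dim A$, and let $K$ be its fraction field. We may assume $d\geq1$.

Besides the containment theorem for regular rings quoted in §1, we use Huneke's uniform Artin–Rees and uniform Briançon–Skoda theorems [Hu1, Theorems 4.12 and 4.13]. For a module-finite $A$-algebra $R$, they say:

**(AR)** For finite $R$-modules $E'\subseteq E$, there is $t$ with $J^{n+t}E\cap E'\subseteq J^nE'$ for all ideals $J$ and all $n$.

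**(BS)** If $R$ is reduced, there is $t$ with $\overline{J^{n+t}}\subseteq J^n$ for all ideals $J$ and all $n$.

For an ideal $I$ of a finite extension domain $R$ of $A$, define
$$I^{\langle n\rangle}=\{f\in R:\ wf\in I^n\text{ for some nonzero }w\in A\text{ that is a nonzerodivisor on }R/I\}.$$
Any such $w$ is also a nonzerodivisor modulo $I^{\langle l\rangle}$. Hence $I^{\langle ln\rangle}\subseteq(I^{\langle l\rangle})^{\langle n\rangle}$.

In §§5.1–5.3, $L/K$ is a finite normal field extension, $G=\operatorname{Aut}(L/K)$, and $R$ is the integral closure of $A$ in $L$. We first bound the norm of an element of $I^{\langle n\rangle}$ under an inertia group. We then use normality to pass from the norm to the element itself. A compactness argument combines the resulting estimates.

### 5.1. An estimate for norms

The first lemma is a variant, valid in all characteristics, of the Jacobian estimate in [HH1].

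**Lemma 5.1.** *Let $A[y]=A[Y]/(F)$ with $F$ monic. For every ideal $\mathfrak a\subseteq A[y]$ and $N=(d+1)n$, one has $F'(y)^{2N}\mathfrak a^{(N)}\subseteq\mathfrak a^n$.*

*Proof.* Put $S=A[Y]$ and $\Delta=F'(Y)$, and let $\mathfrak b\subseteq S$ be the preimage of $\mathfrak a$. Taylor expansion gives
$$F(Y+\Delta U)=F+\Delta^2(U+U^2Q(U))\qquad\text{with }Q\in S[U].$$
There is $\theta\in ZS[[Z]]$ with $\theta+\theta^2Q(\theta)=-Z$. The $A$-algebra map $\phi:S\to S[[Z]]$ given by $Y\mapsto Y+\Delta\theta$ satisfies $\phi(s)\equiv s\pmod Z$ and $\phi(F)=F-\Delta^2Z$.

Let $\mathfrak c=(\mathfrak b,Z)^N+(F-\Delta^2Z)\subseteq S[[Z]]$. Define an $S$-linear map $\epsilon:S[[Z]]\to S$ by
$$\epsilon\Big(\sum s_iZ^i\Big)=\sum_{i<N}s_iF^i\Delta^{2(N-i)}.$$
It sends $(F-\Delta^2Z)\sum s_iZ^i$ to $s_{N-1}F^N\Delta^2$. Since $F\in\mathfrak b$, it follows that $\epsilon(\mathfrak c)\subseteq\mathfrak b^N$.

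Let $s\in S$ lift an element of $\mathfrak a^{(N)}$. Then $ws\in\mathfrak b^N+(F)$ for some nonzerodivisor $w$ on $S/\mathfrak b$, so $\phi(w)\phi(s)\in\mathfrak c$. As $w^N\in(\phi(w),Z^N)$, we get $w^N\phi(s)\in\mathfrak c$. Hence $\epsilon(\phi(s))\in\mathfrak b^{(N)}$.

The ring $S$ is regular of dimension $d+1$, so $\mathfrak b^{(N)}\subseteq\mathfrak b^n$. Finally, $\epsilon(\phi(s))\equiv\Delta^{2N}s\pmod F$. ∎

We will also use the following observation. Let $K\subseteq L'\subseteq L$, put $r=[L:L']$ and $R'=R\cap L'$, and let $\mathfrak b\subseteq R$ be an ideal stable under $\operatorname{Aut}(L/L')$. Then
$$\mathfrak b^r\subseteq\overline{(\mathfrak b\cap R')R}. \tag{5}$$
Indeed, the characteristic polynomial over $L'$ of any $x\in\mathfrak b$ has its nonleading coefficients in $\mathfrak b\cap R'$. So $x^r\in(\mathfrak b\cap R')R$.

Fix a prime $\mathfrak q$ of $R$, with residue field $\kappa$ and inertia group
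$$H=\{\sigma\in G:\ \sigma x-x\in\mathfrak q\text{ for all }x\in R\}.$$
Let $q$ be the inseparable degree of $L/K$, and put $\operatorname{Nm}(f)=\prod_{\sigma\in H}\sigma(f)^q$.

**Lemma 5.2.** *There are $c\in R\setminus\mathfrak q$ and $a\geq1$ such that $\operatorname{Nm}(c^nf)\in I^n$ for all ideals $I$, all $n\geq1$ and all $f\in I^{\langle an\rangle}$.*

*Proof.* Let $L'$ be the fixed field of $H$ in the separable closure of $K$ in $L$. Put $R'=R\cap L'$ and $r=[L:L']=q|H|$. Then $\operatorname{Nm}$ is the norm of $L/L'$.

We first find $y\in R'$ with $y-\sigma y\notin\mathfrak q$ for all $\sigma\in G\setminus H$. Let $D$ be the stabilizer of $\mathfrak q$. The group $D/H$ acts faithfully on $\kappa$, so some nonzero element of $\kappa$ has trivial stabilizer. Let $\mathfrak c$ be the intersection of the conjugates of $\mathfrak q$ other than $\mathfrak q$. It has nonzero image in $R/\mathfrak q$. After multiplying by an element of $A\setminus\mathfrak q$, we may therefore lift our element to some $z\in\mathfrak c$.

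Let $j$ be the largest power of $\operatorname{char}\kappa$ dividing $|H|$, with $j=1$ in characteristic zero. Let $y$ be the $q$-th power of the $j$-th elementary symmetric function of $(\sigma z)_{\sigma\in H}$. Then $y\in R'\cap\mathfrak c$, and
$$y\equiv\binom{|H|}{j}^qz^{jq}\pmod{\mathfrak q}.$$
This residue is nonzero and has trivial stabilizer in $D/H$. For $\sigma\notin D$ we have $\sigma y\in\mathfrak q$. So $y$ has the required property.

It follows that $L'=K(y)$. If $F\in A[Y]$ is the minimal polynomial of $y$, then $g=F'(y)\notin\mathfrak q$. By the classical conductor formula, $gR'\subseteq A[y]$.

Let $t$ be a constant for (BS) in $R'$. Put $a=r(d+1+t)$ and $N=(d+1)n$. Let $f\in I^{\langle an\rangle}$, so that $wf\in I^{r(N+t)}$ for some nonzero $w\in A$ that is a nonzerodivisor on $R/I$. Put $\mathfrak b=\prod_{\sigma\in H}\sigma(I)$ and $I'=I\cap R'$. By (5),
$$w^r\operatorname{Nm}(f)\in\mathfrak b^{r(N+t)}\cap R'\subseteq\overline{I'^{\,N+t}}\subseteq I'^{\,N}.$$

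Let $\mathfrak a=I\cap A[y]$. Then $gI'\subseteq\mathfrak a$, and $w$ is a nonzerodivisor modulo $\mathfrak a$. Hence $g^N\operatorname{Nm}(f)\in\mathfrak a^{(N)}$. Lemma 5.1 gives $g^{3N}\operatorname{Nm}(f)\in I^n$. Take $c=g^{3(d+1)}$. ∎

For $\mathfrak q=0$ we have $\operatorname{Nm}(f)=f^q$. Apply the lemma with $q(t+1)n$ in place of $n$, where $t$ is now a constant for (BS) in $R$. We obtain $c_0\ne0$ and $a_0$ such that
$$c_0^{\,n}I^{\langle a_0n\rangle}\subseteq\overline{I^{(t+1)n}}\subseteq I^n\qquad\text{for all }I\text{ and }n\geq1. \tag{6}$$

### 5.2. Removing the norm

The next statement is a relative form of the qualitative Izumi–Rees theorem [Re]. What matters is that it is uniform in $J$.

**Proposition 5.3.** *For every $m\geq1$ there are $M\geq1$ and $c\in R\setminus\mathfrak q$ such that, for all ideals $J\supseteq\mathfrak q$ and all $f\in R$,*
$$\operatorname{Nm}(f)\in J^M\ \Longrightarrow\ cf\in J^m.$$

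*Proof.* Suppose not. Let $\Lambda$ be the set of pairs $\lambda=(M_\lambda,c_\lambda)\in\mathbb Z_{>0}\times(R\setminus\mathfrak q)$, directed by size in the first entry and by divisibility in the second. For each $\lambda$, choose $J_\lambda\supseteq\mathfrak q$ and $f_\lambda$ with
$$\operatorname{Nm}(f_\lambda)\in J_\lambda^{M_\lambda},\qquad c_\lambda f_\lambda\notin J_\lambda^m.$$

**Step 1: a flat algebra.** For a finite $R$-module $E$, call $(x_\lambda)\in E^\Lambda$ *null* if, for every $n$, we have $x_\lambda\in J_\lambda^nE$ for all large $\lambda$. Let $\Phi(E)$ be the quotient of $E^\Lambda$ by the null families.

The functor $\Phi$ is exact. To see this, let $0\to E'\to E\to E''\to0$ be exact. By (AR), a family in $E'$ that is null in $E$ is null in $E'$. Also, every null family $(x_\lambda)$ in $E''$ lifts to a null family in $E$: take the largest $n_\lambda\le M_\lambda$ with $x_\lambda\in J_\lambda^{n_\lambda}E''$, and lift $x_\lambda$ to $J_\lambda^{n_\lambda}E$.

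Put $B=\Phi(R)$. Using finite presentations, we get $\Phi(E)=B\otimes_RE$. So $B$ is a flat $R$-algebra.

If $E$ is a domain that is a finite $R$-algebra, then $\Phi(E)$ is reduced. This is because $x^2\in J^{2(n+t)}E$ implies $x\in J^nE$, by (BS) for $E$. Every finite field extension of $\kappa$ is a localization of such an $E$. Hence $B\otimes_R\kappa$ is geometrically reduced over $\kappa$.

The group $H$ preserves every ideal containing $\mathfrak q$, so it acts on $B$. It acts trivially on $B/\mathfrak qB=\Phi(R/\mathfrak q)$. The class $f\in B$ of $(f_\lambda)$ satisfies $\prod_{\sigma\in H}\sigma(f)^q=0$.

**Step 2: normality.** Write $B_{\mathfrak q}=B\otimes_RR_{\mathfrak q}$. Let $C$ be the localization of $B_{\mathfrak q}$ at a prime minimal over $\mathfrak qB_{\mathfrak q}$. By Step 1, the maximal ideal of $C$ is $\mathfrak qC$, and its residue field is separable over $\kappa$.

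This maximal ideal is finitely generated. So the completion $\widehat C$ is Noetherian, and $\widehat C/\mathfrak q^n\widehat C=C/\mathfrak q^nC$ for all $n$. By the local flatness criterion, $R_{\mathfrak q}\to\widehat C$ is flat. Its closed fibre is a separable field extension, so the map is formally smooth for the adic topologies.

André's theorem [An] says that a formally smooth local map from an excellent local ring to a Noetherian local ring is regular. Since $R_{\mathfrak q}$ is normal, $\widehat C$ is normal. Being local, it is a domain.

The group $H$ fixes every prime of $B/\mathfrak qB$, so it acts on $\widehat C$. The equation $\prod\sigma(f)^q=0$ now forces $f=0$ in $\widehat C$. In particular, $f\in\mathfrak q^mC$.

**Step 3: descent.** By flatness, each $\mathfrak q^iB_{\mathfrak q}/\mathfrak q^{i+1}B_{\mathfrak q}$ is free over the reduced ring $B\otimes_R\kappa$. An element of this module that vanishes at every minimal prime of $B\otimes_R\kappa$ is therefore zero. By Step 2 and induction on $i$, we get $f\in\mathfrak q^mB_{\mathfrak q}$.

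Thus $cf\in\mathfrak q^mB$ for some $c\in R\setminus\mathfrak q$. Consequently $cf_\lambda\in\mathfrak q^m+J_\lambda^m=J_\lambda^m$ for all large $\lambda$. This is a contradiction once $c$ divides $c_\lambda$. ∎

Combining Lemma 5.2 and Proposition 5.3, we find for every prime $\mathfrak q$ and every $m$ an element $c\notin\mathfrak q$ and an integer $l$ such that
$$c\,I^{\langle l\rangle}\subseteq(I+\mathfrak q)^m\qquad\text{for all ideals }I. \tag{7}$$

### 5.3. Compactness and linearity

**Lemma 5.4.** *For every $m$ there is $l$ such that $I^{\langle l\rangle}\subseteq I^m$ for all ideals $I$.*

*Proof.* By (BS), it suffices to prove this with $\overline{I^m}$ in place of $I^m$. Suppose it fails, and choose $f_j\in I_j^{\langle j\rangle}\setminus\overline{I_j^m}$ for each $j\ge1$. The valuative criterion gives real valuations $v_j$, nonnegative on $R$, with $v_j(I_j)=1$ and $v_j(f_j)<m$.

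Fix a nonprincipal ultrafilter on the positive integers, and let $v(x)=\lim v_j(x)\in[0,\infty]$ along it. Then $\mathfrak q=\{x\in R:v(x)>0\}$ is a prime ideal. Since it is finitely generated, there is $0<\delta\le1$ with $v_j(\mathfrak q)\ge\delta$ for almost all $j$.

Choose $m'$ with $m'\delta\geq m+1$, and take $c$ and $l$ from (7) for $\mathfrak q$ and $m'$. For almost all $j$ we have $v_j(cf_j)\ge m'\delta$, and hence $v_j(c)\ge1$. This contradicts $c\notin\mathfrak q$. ∎

We now bootstrap as in [HKV, HK]. By (AR) for $c_0R\subseteq R$, there is $t$ with $J^{n+t}:c_0\subseteq J^n$ for all $J$ and $n$. Choose $l$ with $I^{\langle l\rangle}\subseteq I^{t+1}$ for all $I$. Applying (6) to $I^{\langle l\rangle}$ gives
$$c_0^{\,n}I^{\langle la_0n\rangle}\subseteq(I^{\langle l\rangle})^n\subseteq I^{(t+1)n}.$$
Cancel the $n$ factors $c_0$ one at a time. With $h_0=la_0$, we obtain
$$I^{\langle h_0n\rangle}\subseteq I^n\qquad\text{for all ideals }I\subseteq R\text{ and all }n\geq1. \tag{8}$$

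### 5.4. End of the proof

Let $R_1$ be any normal domain that is a finite extension of $A$. Embed its fraction field $L_1$ in a finite normal extension $L$ of $K$, and let $R$ be as above. Put $r=[L:L_1]$, and let $t$ be a constant for (BS) in $R_1$.

Given $I\subseteq R_1$, let $U$ be the set of nonzero elements of $A$ that are nonzerodivisors on $R_1/I$. Put $\mathfrak b=U^{-1}(IR)\cap R$. Then $I^{\langle n\rangle}\subseteq\mathfrak b^{\langle n\rangle}$, and $\mathfrak b$ is stable under $\operatorname{Aut}(L/L_1)$.

Also $\mathfrak b\cap R_1\subseteq U^{-1}\overline I$, so $(\mathfrak b\cap R_1)^{t+1}\subseteq U^{-1}I\cap R_1=I$. By (5), $\mathfrak b^{r(t+1)}\subseteq\overline{IR}$. With $h_1=h_0r(t+1)$, containment (8) yields
$$I^{\langle h_1n\rangle}\subseteq\overline{I^nR}\cap R_1=\overline{I^n}. \tag{9}$$

Now let $I$ be nonzero and proper. Group the components of a minimal primary decomposition by height, so that $I=I_1\cap\dots\cap I_d$. Here $I_j$ is either the unit ideal or has all its associated primes of height $j$. We claim that
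$$I^{(n)}\subseteq I_j^{(n)}=I_j^{\langle n\rangle}.$$
The inclusion holds because $\operatorname{Ass}(R_1/I_j)\subseteq\operatorname{Ass}(R_1/I)$.

For the equality, let $U$ be the set attached to $I_j$ as above. Contraction of primes from $R_1$ to $A$ preserves heights. By prime avoidance, a prime that contains $I_j$ and misses $U$ has height at most $j$, so it is minimal over $I_j$. Thus every nonzerodivisor modulo $I_j$ becomes a unit in $U^{-1}(R_1/I_j^n)$. This proves the claim.

If $f\in I^{(h_1d(t+1)n)}$, then (9) gives
$$f^d\in\prod_{j=1}^d\overline{I_j^{\,d(t+1)n}}\subseteq\overline{I^{\,d(t+1)n}}.$$
Hence $f\in\overline{I^{(t+1)n}}\subseteq I^n$. So Theorem C holds for $R_1$, with $h=h_1d(t+1)$.

By Noether normalization and Cohen's structure theorem, this covers all normal affine domains over a field and all complete normal local domains. The property passes to localizations, by contracting ideals. Finally, an excellent normal local domain $R_2$ has normal completion, and faithful flatness gives
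$$I^{(hn)}\subseteq(I\widehat{R_2})^{(hn)}\cap R_2\subseteq I^n\widehat{R_2}\cap R_2=I^n.$$
This completes the proof of Theorem C. ∎
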